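\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{q}{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Two-generator subgroups of surface braid groups and Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two elements of the pure braid group of any orientable surface commute or generate a free group. This extends a theorem of Leininger and Margalit for the disk and answers a question of Church. The same alternative holds in the Torelli group of any surface of genus at most two, with any number of punctures and boundary components. We also prove that in every mapping class group it holds after passing to a power that depends only on the surface.
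\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected surface, and let $PB_n(S)$ be the fundamental group of the space of ordered $n$-tuples of distinct points in its interior. When $S$ is a disk, Leininger and Margalit \cite{LM} proved that noncommuting elements of this group satisfy no relation. Church asked whether this is true for other surfaces. Leininger and Margalit conjectured that it is, and they made the same conjecture for Torelli groups \cite[\S 5]{LM}.

For $S$ orientable and of finite type, let $\bar S$ be the closed surface obtained by filling the punctures and capping the boundary. The \emph{Torelli group} $\I(S)$ consists of the elements of the mapping class group $\Mod(S)$ that fix each puncture and act trivially on $H_1(\bar S,\Z)$. This is the largest of the usual versions of the Torelli group.

\begin{main}
Let $\Gamma$ be one of the following groups:
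\begin{enumerate}
\item $PB_n(S)$, where $S$ is any orientable surface and $n\geq 0$;
\item $\I(S)$, where $S$ is an orientable surface of finite type and genus at most $2$.
\end{enumerate}
Then any two elements of $\Gamma$ commute or generate a free group.
\end{main}

The theorem of \cite{LM} is the case of the disk in (1), and the case of genus $0$ in (2). For a closed surface of genus $2$, statement (2) follows from Mess's theorem that the Torelli group is free \cite{mess}. The model for such results is Baudisch's theorem on right-angled Artin groups \cite{baudisch}. It does not apply here, since pure braid groups are in general not even virtually special \cite{WY}.

Orientability is needed in (1). Suppose that $S$ is nonorientable and not the projective plane, and that $n\geq 2$. Place two base points close together on the core of a M\"obius band that misses the others. Let $z$ be the full twist of these two points, and let $t$ slide both once around the core. Then $z$ has infinite order and $tzt^{-1}=z^{-1}$, so $\langle z,t\rangle$ is neither abelian nor free.

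We do not settle the conjecture on Torelli groups in genus at least $3$. We do reduce it to the case of irreducible subgroups for closed surfaces.

\begin{theorem}\label{reduce}
Let $S$ be an orientable surface of finite type, and let $G<\I(S)$ be a two-generator subgroup that is neither abelian nor free. Then there is a closed surface $S'$ with $3\leq \operatorname{genus}(S')\leq\operatorname{genus}(S)$ and a homomorphism $G\to\I(S')$ whose image is neither abelian nor free and fixes no curve. If $S$ is closed and $G$ fixes a curve, then $S'$ can be taken to have smaller genus than $S$.
\end{theorem}

In particular, for the closed surface of genus $3$ the conjecture holds for every pair of elements that fix a common curve.

Ivanov \cite{ivanov} and McCarthy \cite{mccarthy} showed that any two mapping classes have powers that commute or generate a free group. Question 1 of \cite{LM} asks whether the power can be made to depend only on the surface. We answer this in every genus.

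\begin{theorem}\label{powers}
For each orientable surface $S$ of finite type there is an $N>0$ such that, for all $g,h\in\Mod(S)$, the elements $g^N$ and $h^N$ commute or generate a free group.
\end{theorem}

Fujiwara \cite{fuji2} proved this when $g$ and $h$ are pseudo-Anosov. Mangahas \cite{man1} proved it for pairs of multitwists and for pairs with overlapping pseudo-Anosov components. In the remaining cases she found free subgroups generated by other short words. Hagen, Martin and Sartori \cite{HMS} call the conclusion the \emph{uniform power alternative}, and establish it for free-by-cyclic groups and many relatively hyperbolic groups. Oh and Park \cite{OP} obtain a version for certain hierarchically hyperbolic groups, with an exponent depending on the elements.

Our proof of the Main Theorem follows the plan of \cite{LM}: fill a puncture, and apply a theorem of Jaco--Shalen or one of Kapovich--Weidmann. The argument in \cite{LM} ends with Whittlesey's theorem that nontrivial Brunnian mapping classes of a sphere are pseudo-Anosov. As pointed out there, this fails for general surfaces. Our replacement is a description of fixed sets in Bass--Serre trees (Lemma~\ref{ball}), which lets us check freeness directly. The result is a general theorem on extensions of surface groups, Theorem~\ref{ext}. For the related case of mapping tori of free groups, see \cite{ABKV}.

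\section{Reduction to extensions of surface groups}\label{reduction}

From now on surfaces are connected and orientable, and curves are isotopy classes of essential simple closed curves. Let $F_2$ be the free group of rank $2$. Call a two-generator group \emph{standard} if it is abelian or isomorphic to $F_2$.

\begin{lemma}\label{easy}
Let $G=\langle g,h\rangle$. Each of the following implies that $G$ is standard.
\begin{enumerate}
\item $G$ maps onto $F_2$.
\item $G$ embeds in a direct product, and its projection to each factor is standard.
\item $G$ lies in a mapping class group and has a torsion-free central subgroup $Z$ with $G/Z$ standard.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $F_2$ is Hopfian, and (2) follows from (1). In (3) we may assume that $G/Z$ is abelian. Then $G$ is solvable, and hence virtually abelian \cite{BLM}. So $[g,h]^{k^2}=[g^k,h^k]=1$ for some $k>0$. Since $[g,h]\in Z$, we get $[g,h]=1$.
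\end{proof}

The letter $\Sigma$ will denote a surface of finite type without boundary and with $\chi(\Sigma)<0$. We view $\Mod(\Sigma)$ as a subgroup of $\Out(\pi_1(\Sigma))$.

\begin{theorem}\label{ext}
Let
\[1\to\pi_1(\Sigma)\to E\to B\to 1\]
be an exact sequence of groups such that the outer action $B\to\Out(\pi_1(\Sigma))$ has image in $\I(\Sigma)$. If a two-generator subgroup of $E$ has standard image in $B$, then it is standard.
\end{theorem}

\begin{proof}[Proof of the Main Theorem assuming Theorem~\ref{ext}]
For (1), note that two braids and any given relation between them are carried by a compact subsurface. So we may assume that $S$ has finite type and, passing to the interior, no boundary. We induct on $n$. Let $n\geq1$, and let $S^\circ$ be $S$ with $n-1$ points removed. If $\chi(S^\circ)\geq0$, then $PB_n(S)$ is abelian. Otherwise $\pi_1(S^\circ)$ has trivial center, and the Fadell--Neuwirth fibration \cite{FN} gives an exact sequence
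\[1\to\pi_1(S^\circ)\to PB_n(S)\to PB_{n-1}(S)\to1.\]
The outer action is by homeomorphisms that fix each puncture and are isotopic to the identity on $\bar S$. Thus Theorem~\ref{ext} completes the inductive step.

For (2), we prove the following statement for $S$ of any genus.
\begin{quote}
$(*)$ \emph{A two-generator subgroup of $\I(S)$ with standard image in $\I(\bar S)$ is standard.}
\end{quote}
Capping the boundary components with punctured disks gives a homomorphism whose kernel is central and torsion-free. By Lemma~\ref{easy}(3), we may assume that $S$ has no boundary. Now induct on the number of punctures. Let $S'$ be the result of filling one of them. If $\chi(S')\geq0$, then $\I(S)$ is trivial. Otherwise the Birman exact sequence \cite[\S4.2]{primer} restricts to
\[1\to\pi_1(S')\to\I(S)\to\I(S')\to1,\]
and Theorem~\ref{ext} applies. This proves $(*)$. Since $\I(\bar S)$ is trivial in genus $0$ and $1$ and free in genus $2$ \cite{mess}, statement (2) follows.
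\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduce} assuming Theorem~\ref{ext}]
By $(*)$, the image of $G$ in $\I(\bar S)$ is not standard. So we may assume that $S$ is closed, and then its genus is at least $3$. If $G$ fixes no curve, we are done. Suppose that $G$ fixes a curve $c$. By Lemma~\ref{pure} below, cutting along $c$ gives a homomorphism $G\to\prod_Q\I(Q)$, where $Q$ runs over the components of $S-c$. Its kernel is central and lies in the group generated by the Dehn twist $T_c$. By Lemma~\ref{easy}, the image of $G$ in some $\I(Q)$ is not standard. The genus of $Q$ is smaller than that of $S$, and we repeat the argument with $Q$.
\end{proof}

\section{Cutting along curves}\label{cutting}

This section contains the ingredients for the proof of Theorem~\ref{ext}.

\subsection{Restrictions}

A \emph{multicurve} is a set of distinct, pairwise disjoint curves. We regard its complementary components as punctured surfaces.

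\begin{lemma}\label{pure}
The group $\I(\Sigma)$ is torsion-free. If $f\in\I(\Sigma)$ preserves a multicurve $\sigma$, then $f$ preserves each curve of $\sigma$ and each of its sides. Moreover, the restriction $f_Q$ of $f$ to each component $Q$ of $\Sigma-\sigma$ lies in $\I(Q)$.
\end{lemma}

\begin{proof}
An element of finite order is represented by a periodic homeomorphism of $\bar\Sigma$ that fixes the punctures and acts trivially on homology. In genus at least $2$ it is the identity \cite[Theorem 6.8]{primer}. In genus $1$ it is a translation with a fixed point, and in genus $0$ it is a rotation with three fixed points. So it is the identity in these cases as well.

Replace each puncture of $\Sigma$ by a one-holed torus. A representative of $f$ that is the identity near the punctures extends to this closed surface, and the extension acts trivially on homology. By a theorem of Ivanov \cite[Theorem 1.2]{ivanov}, such a homeomorphism preserves each curve of an invariant multicurve, together with its orientation. This gives the second statement. In particular, $f_Q$ fixes each puncture of $Q$.

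Finally, let $\alpha$ and $\beta$ be oriented loops in $Q$. Since $f(\alpha)$ and $\alpha$ are homologous in $\bar\Sigma$, they have the same algebraic intersection number with $\beta$. The intersection form on $H_1(\bar Q,\Z)$ is nondegenerate, so $f_Q\in\I(Q)$.
\end{proof}

Let $\sigma(f)$ be the canonical reduction system of $f\in\I(\Sigma)$ \cite{BLM}. By Lemma~\ref{pure}, it is the smallest $f$-invariant multicurve for which every $f_Q$ is trivial or pseudo-Anosov. It is empty exactly when $f$ is trivial or pseudo-Anosov. It is preserved by the centralizer of $f$, and no curve fixed by $f$ crosses it. For any $f$-invariant multicurve containing $\sigma(f)$, the restrictions $f_Q$ are again trivial or pseudo-Anosov.

\subsection{Trees}\label{trees}

Write $\pi=\pi_1(\Sigma)$, and identify $\pi$ with its group of inner automorphisms. Let $A<\I(\Sigma)$ be abelian, and let $E_A<\Aut(\pi)$ be its preimage. Then $E_A$ is a torsion-free extension of $A$ by $\pi$. We write $\bar s$ for the image of $s\in E_A$ in $A$.

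Suppose that $A$ preserves a nonempty multicurve $\sigma$. Let $T_\sigma$ be the tree dual to the preimage of $\sigma$ in the universal cover of $\Sigma$, with edges of length $1$. Elements of $E_A$ are induced by lifts of homeomorphisms, so the action of $\pi$ on $T_\sigma$ extends to $E_A$. By Lemma~\ref{pure}, this action has no inversions, and vertices in the same orbit lie over the same component of $\Sigma-\sigma$.

Write $\pi_x$ and $\pi_e$ for the stabilizers in $\pi$ of a vertex $x$ and an edge $e$. If $x$ lies over $Q$, then $\pi_x\cong\pi_1(Q)$ is a nonabelian free group. An element $s\in E_A$ fixing $x$ acts on $\pi_x$ by an automorphism representing $\bar s_Q$. The groups $\pi_e$ are maximal cyclic subgroups of $\pi$, and distinct edges give distinct subgroups. We record two consequences.
\begin{enumerate}
\item[(T1)] The stabilizer in $E_A$ of a vertex over $Q$ is an extension of an abelian group by $\pi_1(Q)$, with outer action in $\I(Q)$.
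\item[(T2)] The stabilizer in $E_A$ of an edge is nontrivial and metabelian.
\end{enumerate}

\subsection{Fixed sets}

We keep this notation, and write $\Fix(s)$ for the fixed set of $s\in E_A$ in $T_\sigma$.

\begin{lemma}\label{central}
Suppose that $\sigma(\bar s)\subset\sigma$.
\begin{enumerate}
\item If $s$ fixes a vertex $x$, and a nonzero power of $s$ fixes two edges at $x$, then $s$ centralizes $\pi_x$ and fixes every edge at $x$.
\item $\Fix(s^k)=\Fix(s)$ for all $k\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $x$ lie over $Q$, and let $s^k$ fix the edges $e\neq e'$ at $x$. Then $s^{2k}$ centralizes the nonabelian group $\langle\pi_e,\pi_{e'}\rangle<\pi_x$. This group contains a nonperipheral element of $\pi_1(Q)$, because every nonelementary Fuchsian group contains a hyperbolic element. No nonzero power of a pseudo-Anosov map fixes the conjugacy class of such an element. Hence $\bar s_Q$ is trivial, and $s$ acts on $\pi_x$ as conjugation by some $\gamma\in\pi_x$. Since $\gamma^{2k}$ centralizes a nonabelian subgroup of a free group, $\gamma=1$. Thus $s$ centralizes the group of each edge at $x$, and so fixes that edge.

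For (2), if $s$ has no fixed point, then neither does $s^k$. Otherwise, suppose that the subtree $\Fix(s^k)$ is larger than $\Fix(s)$. Then some edge $e$ at a vertex of $\Fix(s)$ is fixed by $s^k$ and not by $s$. But $s^k$ fixes both $e$ and $se$, so $s$ fixes $e$ by (1). This is a contradiction.
\end{proof}

\begin{lemma}\label{ball}
Let $s\in E_A$ be nontrivial, with $\Fix(s)\neq\emptyset$. Suppose that either $\bar s=1$ or $\sigma=\sigma(\bar s)$. Then $\Fix(s)$ is the closed ball of radius $r$ about a point $z$, where one of the following holds:
\begin{enumerate}
\item $r=0$, and $z$ is a vertex;
\item $r=1/2$, and $z$ is the midpoint of an edge;
\item $r=1$, and $z$ is a vertex, none of whose neighbors lies in the orbit $E_A\cdot z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Fix(s)$ has at most one edge, then (1) or (2) holds. This is the case when $\bar s=1$, since distinct edge groups in $\pi$ intersect trivially.

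So let $f=\bar s$ and $\sigma=\sigma(f)$, and suppose that $s$ fixes two edges at a vertex $z$. By Lemma~\ref{central}, $s$ centralizes $\pi_z$ and fixes every edge at $z$. Let $y$ be a neighbor of $z$. Say that $z$ lies over $Q$, that $y$ lies over $Q'$, and that the edge between them lies over the curve $a$. Set $R=Q\cup a\cup Q'$, which is a component of the complement of $\sigma-\{a\}$. The restriction $f_Q$ is trivial. The restriction $f_R$ is nontrivial, by the minimality of $\sigma(f)$.

Suppose that $Q'=Q$. Then $a$ is nonseparating in $R$, and $f_R$ is trivial on $R-a$. Hence $f_R=T_a^k$ with $k\neq0$. This acts nontrivially on $H_1(\bar R,\Z)$, contrary to Lemma~\ref{pure}. So $Q'\neq Q$, and in particular $y\notin E_A\cdot z$.

Suppose next that $s$ fixes a second edge at $y$. Then $s$ centralizes $\pi_y$ as well. Since $Q\neq Q'$, the groups $\pi_z$ and $\pi_y$ generate $\pi_1(R)$, so $f_R$ is trivial. This is a contradiction. Thus $\Fix(s)$ is the ball of radius $1$ about $z$.
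\end{proof}

\subsection{Two-generator subgroups}

We use the same two theorems as \cite{LM}. The first is due to Jaco and Shalen \cite[Theorem VI.4.1]{JS}.
\begin{quote}
\emph{A two-generator subgroup of the fundamental group of a compact orientable atoroidal Haken $3$-manifold is free, abelian, or of finite index.}
\end{quote}
The second is due to Kapovich and Weidmann \cite[Theorem 1]{KW}.
\begin{quote}
\emph{Let a torsion-free group act on a tree without inversions and with nontrivial edge stabilizers. Let $G$ be a two-generator subgroup that is neither abelian nor free. Then $G$ has a generating pair $s,t$ such that some nonzero power of $s$ has a fixed point in common with a nonzero power of $t$ or of $tst^{-1}$.}
\end{quote}

\section{Proof of Theorem~\ref{ext}}

We induct on the complexity $\xi(\Sigma)=3\operatorname{genus}(\Sigma)-3+p$, where $p$ is the number of punctures. Each component of the complement of a nonempty multicurve has smaller complexity.

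Let $G<E$ be a two-generator subgroup with standard image in $B$. By Lemma~\ref{easy}(1), we may assume that this image is abelian. Let $A<\I(\Sigma)$ be the image of $G$ under the outer action. Since $\pi$ has trivial center, $E$ embeds in $B\times\Aut(\pi)$. By Lemma~\ref{easy}(2), it suffices to treat the image of $G$ in $\Aut(\pi)$. So we assume that $G<E_A$.

\medskip
\noindent\textbf{Case 1.} $A$ is trivial.

\medskip
Here $G<\pi$. Either $\pi$ is free, or $\Sigma$ is closed and $G$ has infinite index. In both cases $G$ is free.

\medskip
\noindent\textbf{Case 2.} $A$ contains a pseudo-Anosov element.

\medskip
The centralizer of a pseudo-Anosov element is virtually cyclic, and $A$ is torsion-free. So $A=\langle f\rangle$ with $f$ pseudo-Anosov. Then $E_A$ is the fundamental group of the mapping torus $M_f$, whose compact core is Haken and atoroidal. We have
\[H_1(M_f,\Q)\cong\Q\oplus H_1(\Sigma,\Q)/(f_*-1)H_1(\Sigma,\Q).\]
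In positive genus, the second summand maps onto $H_1(\bar\Sigma,\Q)$. In genus $0$ it is all of $H_1(\Sigma,\Q)$. Either way $b_1(M_f)\geq3$, and the same bound holds for every finite cover. Hence $G$ has infinite index, and it is standard by the Jaco--Shalen theorem.

\medskip
\noindent\textbf{Case 3.} $A$ is nontrivial and contains no pseudo-Anosov element.

\medskip
Suppose that $G$ is not standard. For each nontrivial $f\in A$, the multicurve $\sigma(f)$ is nonempty and $A$-invariant. Let $\sigma_0$ be a maximal $A$-invariant multicurve. Its curves are fixed by every $f\in A$, so they do not cross $\sigma(f)$. By maximality, $\sigma_0$ contains every $\sigma(f)$.

Apply the Kapovich--Weidmann theorem to the action on $T_{\sigma_0}$. By Lemma~\ref{central}(2), we obtain generators $s,t$ of $G$ such that $s$ has a fixed point in common with $t$ or with $s'=tst^{-1}$. In either case $s$ and $s'$ have a common fixed point. Also $s\neq1$, as $G$ is not cyclic.

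Let $\sigma=\sigma_0$ if $\bar s=1$, and let $\sigma=\sigma(\bar s)$ otherwise. Collapsing the edges over $\sigma_0-\sigma$ gives an equivariant map $T_{\sigma_0}\to T_\sigma$. So $s$ and $s'$ have a common fixed point in $T_\sigma$, where we work from now on. By (T1) and the inductive hypothesis, every two-generator subgroup of $E_A$ that fixes a point of $T_\sigma$ is standard. In particular, $G$ fixes no point.

By Lemma~\ref{ball}, $\Fix(s)$ is a ball of radius $r$ about a point $z$. So $\Fix(s')$ is the ball of radius $r$ about $tz$. The two balls meet, and $tz\neq z$, so $r>0$. If $r=1/2$, they are distinct edges with a common vertex. If $r=1$, then $z$ and $tz$ are not adjacent, by Lemma~\ref{ball}(3). In both cases $d(z,tz)=2r$, and the midpoint $y$ of $[z,tz]$ is a vertex fixed by
\[H=\langle s,s'\rangle.\]
Thus $H$ is standard. An element commuting with $s$ preserves $\Fix(s)$, and so fixes its center $z$. But $z\notin\Fix(s')$. Therefore $H$ is free with basis $s,s'$.

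Let $e$ and $e'$ be the edges at $y$ that point toward $z$ and $tz$. By (T2), the stabilizer of $e$ in $H$ is a metabelian subgroup of a free group, and hence is cyclic. It contains the basis element $s$, so it equals $\langle s\rangle$. Likewise the stabilizer of $e'$ in $H$ is $\langle s'\rangle$. These two subgroups are not conjugate in $H$, so no element of $H$ takes $e$ to $e'$. Consequently:
\begin{equation}\label{distinct}
\text{the edges } ue\ \ (u\in H/\langle s\rangle)\ \text{ and }\ ue'\ \ (u\in H/\langle s'\rangle)\ \text{ are all distinct.}
\end{equation}

Let $F$ be the free group on letters $a,b$, and define $\varphi:F\to G$ by $a\mapsto s$ and $b\mapsto t$. Put $a'=bab^{-1}$. Then $F$ is the HNN extension of $V=\langle a,a'\rangle$ in which $b$ conjugates $a$ to $a'$. Let $X$ be its Bass--Serre tree, and let $o$ be the vertex with stabilizer $V$. The edge $\varepsilon=[b^{-1}o,o]$ has stabilizer $\langle a\rangle$. The edges at $o$ are $u\varepsilon$ for $u\in V/\langle a\rangle$, and $ub\varepsilon$ for $u\in V/\langle a'\rangle$. Note that $\varphi$ maps $V$ isomorphically onto $H$.

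The vertices $y$ and $t^{-1}y$ are both fixed by $s$, and both lie at distance $r$ from $z$. They are distinct, because $G$ does not fix $y$. So the segment $[t^{-1}y,y]$ is fixed by $s$ and passes through $z$. Define a $\varphi$-equivariant map $\Phi:X\to T_\sigma$ by sending $o$ to $y$ and $\varepsilon$ homeomorphically onto this segment. The paths $\Phi(\varepsilon)$ and $\Phi(b\varepsilon)$ leave $y$ along $e$ and $e'$, respectively. By \eqref{distinct}, $\Phi$ is locally injective at $o$, and hence everywhere.

A locally injective map of trees is injective. So the kernel of $\varphi$ fixes $o$, that is, it lies in $V$. But $\varphi$ is injective on $V$. Thus $G\cong F_2$, contrary to our assumption. This proves Theorem~\ref{ext}. \qed

\section{Proof of Theorem~\ref{powers}}

By Lemma~\ref{easy}(3), we may assume that $S$ has no boundary. We induct on $\xi(S)$. If $\xi(S)\leq1$, then $\Mod(S)$ is virtually free and the theorem is clear. Assume that $\xi(S)\geq2$.

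Two-generator subgroups of standard groups are standard, so we may replace an exponent by any multiple. Hence we may assume that $g$ and $h$ are nontrivial elements of the kernel $\Gamma$ of the action on $H_1(S,\Z/3\Z)$. This finite-index subgroup is torsion-free, and its elements are pure \cite{ivanov}.

Suppose that $g$ and $h$ fix a common curve $c$. They preserve its sides, and the components of $S-c$ have smaller complexity. The kernel of the cutting homomorphism is central and lies in $\langle T_c\rangle$. So the inductive hypothesis and Lemma~\ref{easy} give a uniform exponent. We therefore assume that $g$ and $h$ fix no common curve.

\medskip
\noindent\textbf{Case 1.} Both $g$ and $h$ are pseudo-Anosov.

\medskip
If nonzero powers of $g$ and $h$ commute, then $\langle g,h\rangle$ is virtually cyclic and torsion-free, hence cyclic. Otherwise, Fujiwara's theorem \cite{fuji2} gives $M=M(S)$ such that $\langle g^n,h^n\rangle\cong F_2$ for all $n\geq M$.

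\medskip
\noindent\textbf{Case 2.} Both $g$ and $h$ are reducible.

\medskip
We use the ping-pong argument of \cite{man1}, allowing annuli. The \emph{domains} of a pure mapping class $f$ are its pseudo-Anosov components, together with the annuli about those curves of $\sigma(f)$ that bound no such component. Write $d_Y$ for the projection distance in a domain $Y$. The following facts are in \cite[\S2]{man2}; the third is Behrstock's inequality \cite{behrstock}.
\begin{enumerate}
\item[(a)] $f$ moves a curve if and only if that curve projects to a domain of $f$.
\item[(b)] There is $c=c(S)>0$ such that $d_Y(f^n\gamma,\gamma)\geq c|n|$ whenever $Y$ is a domain of $f$ and $\gamma$ projects to $Y$.
\item[(c)] Suppose that $Y$ and $Z$ overlap, meaning that $\partial Y$ projects to $Z$ and $\partial Z$ projects to $Y$. If $\gamma$ projects to both and $d_Y(\gamma,\partial Z)\geq10$, then $d_Z(\gamma,\partial Y)\leq4$.
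\item[(d)] A multicurve has projection of diameter at most $2$.
\end{enumerate}

Among all the domains of $g$ and $h$, choose one, $Y$, that is maximal under nesting. Say that it is a domain of $g$. The curves of $\partial Y$ are fixed by $g$, and so are moved by $h$. By (a), $\partial Y$ projects to a domain $Z$ of $h$. If $\partial Z$ did not project to $Y$, then $Y$ would be properly nested in $Z$. So $Y$ and $Z$ overlap.

Among the curves that project to both $Y$ and $Z$, let $X_g$ consist of those with $d_Y(\gamma,\partial Z)\geq10$, and let $X_h$ consist of those with $d_Z(\gamma,\partial Y)\geq10$. These sets are disjoint by (c). Let $|n|\geq14/c$, and let $\gamma$ be a curve that projects to $Y$ and has $d_Y(\gamma,\partial Z)\leq4$. By (b), $d_Y(g^n\gamma,\partial Z)\geq10$. By (d), $g^n\gamma$ crosses $\partial Z$, and so $g^n\gamma\in X_g$.

This applies to some curve of $\partial Z$, so $X_g$ is nonempty. By (c), it also applies to every curve of $X_h$, so $g^nX_h\subset X_g$. Symmetrically, $X_h$ is nonempty and $h^nX_g\subset X_h$. Thus $\langle g^n,h^n\rangle\cong F_2$ for $n\geq14/c$.

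\medskip
\noindent\textbf{Case 3.} One element, say $g$, is pseudo-Anosov, and $h$ fixes a curve $v$.

\medskip
We show that a uniform power of $g$ generates a free group together with $h$ itself. The overlap estimate below is of the kind used by Fujiwara \cite{fuji1}. Analogous arguments for trees and relatively hyperbolic groups appear in \cite{HMS}.

The curve graph of $S$ is hyperbolic \cite{MM}. Write $(x|y)_w$ for the Gromov product. Choose $\delta$ so that geodesic triangles are $\delta$-thin in the tripod sense, and so that
\begin{equation}\label{four}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta
\end{equation}
for all $w,x,y,z$. We need two theorems of Bowditch \cite[Theorems 1.3 and 1.4]{bowditch}. First, there are positive integers $R$ and $K$, depending only on $S$, such that at most $K$ mapping classes move each of two given points at distance at least $R$ by at most $16\delta$. Second, there is $m=m(S)$ such that $f=g^m$ preserves a bi-infinite geodesic $L$. It translates $L$ by an integer $\tau\geq1$.

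Let $p$ be a point of $L$ closest to $v$, and set $\rho=d(v,p)$. For $y\in L$, the points of $[p,v]$ and $[p,y]$ at distance $(v|y)_p$ from $p$ are $\delta$-close. By the choice of $p$,
\begin{equation}\label{proj}
(v|y)_p\leq\delta,\qquad\text{that is,}\qquad d(v,y)\geq\rho+d(p,y)-2\delta.
\end{equation}
Set $L_k=h^kL$, $p_k=h^kp$ and $f_k=h^kfh^{-k}$. Since $hv=v$, inequality \eqref{proj} holds for each pair $L_k,p_k$. Let $D=R+K\tau$. We claim that
\begin{equation}\label{overlap}
(y|y')_v\leq\rho+D\qquad\text{for all } y\in L_k,\ y'\in L_l,\ k\neq l.
\end{equation}

Suppose not. Then $d(p_k,y)$ and $d(p_l,y')$ exceed $D$. Parametrize $[p_k,y]$ and $[p_l,y']$ by arc length as $\alpha$ and $\beta$. For $0\leq u\leq D$, inequality \eqref{proj} shows that $(\alpha(u)|y)_v$ and $(\beta(u)|y')_v$ are at least $\rho+u-2\delta$. Applying \eqref{four} twice gives $(\alpha(u)|\beta(u))_v\geq\rho+u-4\delta$. Both points lie within $\rho+u$ of $v$, so $d(\alpha(u),\beta(u))\leq8\delta$.

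Let $\phi=f_k^{\pm1}$ and $\psi=f_l^{\pm1}$ translate in the directions of $\alpha$ and $\beta$. For $0\leq j\leq K$, the element $\phi^{-j}\psi^j$ moves both $\beta(0)$ and $\beta(R)$ by at most $16\delta$. Two of these $K+1$ elements must coincide, so $\phi^j=\psi^j$ for some $j\neq0$. Then $h^{k-l}$ normalizes $\langle f^j\rangle$. This normalizer is virtually cyclic, so its elements of infinite order are pseudo-Anosov. But $h^{k-l}$ has infinite order and fixes $v$. This proves \eqref{overlap}.

Fix an integer $n>2R+2K+12\delta$, so that $n\tau>2D+12\delta$. Let $x=f^n$ and $x_k=h^kxh^{-k}$. Given $k$ and $j\neq0$, put $w=x_k^jv$ and $q=x_k^jp_k$. Then $q$ is a point of $L_k$ closest to $w$. By \eqref{proj}, $(w|p_k)_q\leq\delta$ and $(v|p_k)_q\geq n\tau-\delta>2\delta$. So \eqref{four} gives $(v|w)_q\leq2\delta$. Since $d(v,q)\geq\rho+n\tau-2\delta$, we obtain
\[d(v,w)\geq\Lambda:=2\rho+n\tau-6\delta\qquad\text{and}\qquad(q|w)_v\geq\rho+n\tau-4\delta.\]
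Define $w'$ and $q'$ in the same way from $l\neq k$ and $j'\neq0$. By \eqref{overlap} and \eqref{four},
\[\rho+D\geq(q|q')_v\geq\min\{\rho+n\tau-4\delta,\ (w|w')_v\}-2\delta.\]
Hence $(w|w')_v\leq P:=\rho+D+2\delta$. Our choice of $n$ gives $\Lambda>2P+2\delta$.

Now consider a word $x_{k_1}^{j_1}\cdots x_{k_r}^{j_r}$ with $r\geq1$, nonzero exponents, and $k_i\neq k_{i+1}$. Let $v_0=v$, and let $v_i$ be the image of $v$ under the product of the first $i$ factors. We have shown that
\[d(v_{i-1},v_i)\geq\Lambda\qquad\text{and}\qquad(v_{i-1}|v_{i+1})_{v_i}\leq P.\]
If $(v_0|v_i)_{v_{i-1}}\leq P+\delta$, then $(v_0|v_{i-1})_{v_i}\geq\Lambda-P-\delta>P+\delta$, and so $(v_0|v_{i+1})_{v_i}\leq P+\delta$ by \eqref{four}. By induction this bound holds for all $i$. Therefore $d(v_0,v_{i+1})\geq d(v_0,v_i)+\Lambda-2P-2\delta>d(v_0,v_i)$, and the word moves $v$.

Every element of the free group on the letters $x,h$ is a reduced word in the $x_k$ followed by a power of $h$. If such an element is trivial in $\Mod(S)$, then it fixes $v$, so the word in the $x_k$ is empty. The power of $h$ is then zero, since $h$ has infinite order. Thus $\langle g^{mn},h\rangle\cong F_2$. As $m$ and $n$ depend only on $S$, this completes the proof of Theorem~\ref{powers}. \qed

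\section{Questions and Conjectures}

\paragraph{\bf Torelli groups} By Theorem~\ref{reduce}, the Leininger--Margalit conjecture is equivalent to the statement that, for a closed surface $S$ of genus at least $3$, every two-generator subgroup of $\I(S)$ that fixes no curve is cyclic or free. Our method does not reach these subgroups, since there is neither a puncture to fill nor a curve to cut along. The following weaker statement is suggested by Theorem~\ref{powers}.

\begin{q}
Is there an exponent $N$, independent of $S$, such that $\langle g^N,h^N\rangle$ is abelian or free for all $g,h\in\I(S)$?
\end{q}

\paragraph{\bf Subgroups of finite index} The Main Theorem provides a subgroup of finite index in each orientable surface braid group in which all two-generator subgroups are standard. Such a subgroup of $\Mod(S)$ would give another proof of Theorem~\ref{powers}.

\begin{q}
Does every mapping class group have a subgroup of finite index in which any two elements commute or generate a free group?
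\end{q}

The level $m$ congruence subgroups do not have this property \cite[\S5]{LM}. The counterexample there uses a power of a Dehn twist about a nonseparating curve. This is the configuration that the Torelli condition excludes in Lemma~\ref{ball}(3).

\begin{thebibliography}{99}

\bibitem{ABKV} N. Andrew, E. A. Bering IV, I. Kapovich and S. Vidussi, \emph{On two-generator subgroups of mapping torus groups}, with an appendix by P. Shalen, arXiv:2405.08985.

\bibitem{baudisch} A. Baudisch, \emph{Subgroups of semifree groups}, Acta Math. Acad. Sci. Hungar. 38 (1981).

\bibitem{behrstock} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BLM} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983).

\bibitem{bowditch} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

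\bibitem{FN} E. Fadell and L. Neuwirth, \emph{Configuration spaces}, Math. Scand. 10 (1962).

\bibitem{primer} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{fuji1} K. Fujiwara, \emph{Subgroups generated by two pseudo-Anosov elements in a mapping class group. I. Uniform exponential growth}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{fuji2} K. Fujiwara, \emph{Subgroups generated by two pseudo-Anosov elements in a mapping class group. II. Uniform bound on exponents}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{HMS} M. Hagen, A. Martin and G. Sartori, \emph{Combination theorems for Wise's power alternative}, arXiv:2503.20620.

\bibitem{ivanov} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{JS} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in $3$-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no. 220.

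\bibitem{KW} I. Kapovich and R. Weidmann, \emph{Two-generated groups acting on trees}, Arch. Math. (Basel) 73 (1999).

\bibitem{LM} C. J. Leininger and D. Margalit, \emph{Two-generator subgroups of the pure braid group}, Geom. Dedicata 147 (2010); arXiv:0812.1783.

\bibitem{man1} J. Mangahas, \emph{Uniform uniform exponential growth of subgroups of the mapping class group}, Geom. Funct. Anal. 19 (2010).

\bibitem{man2} J. Mangahas, \emph{A recipe for short-word pseudo-Anosovs}, Amer. J. Math. 135 (2013); arXiv:1008.2217.

\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves. I. Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{mccarthy} J. McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. 291 (1985).

\bibitem{mess} G. Mess, \emph{The Torelli groups for genus $2$ and $3$ surfaces}, Topology 31 (1992).

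\bibitem{OP} S. Oh and J. Park, \emph{From algebraic orthogonality to RAAG embedding obstructions in hierarchically hyperbolic groups}, arXiv:2608.09535.

\bibitem{WY} X. Wu and S. Ye, \emph{Pure braid groups are RFRS but not virtually special}, arXiv:2608.13978.

\end{thebibliography}

\end{document}
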